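\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Cau}{\operatorname{Cau}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Local spectrum of heavy-tailed reversible Markov chains]
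{Local spectrum of heavy-tailed reversible Markov chains:\\ GOE and Poisson statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random walk on the complete graph with i.i.d.\ conductances whose tail is regularly varying with exponent $\alpha\in(0,1)$. Bordenave, Caputo and Chafa\"i showed that its empirical spectral distribution converges to the expected spectral measure of the random walk on the Poisson weighted infinite tree. We describe the spectrum at the scale of the eigenvalue spacing and prove that it undergoes an Anderson transition. The limiting distribution has a density. For every $\alpha$, the local statistics are those of the Gaussian orthogonal ensemble, and the eigenvectors are extended, throughout the absolutely continuous spectrum of the tree, which contains an interval around zero. For Pareto conductances with small $\alpha$, the same matrix has Poisson statistics and completely localized eigenvectors at intermediate energies. The local limits hold in measure with respect to the energy. Universality is deduced from the invariance of the model under the planting of a finite forest and from an exact computation with the matrix Cauchy law.
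\end{abstract}

\maketitle

\section{Introduction}

Fix $\alpha\in(0,1)$, and let $\cL$ be a law on $[0,\infty)$ whose tail is regularly varying with index $-\alpha$. As in \cite{BCC}, we write $\cL\in\mathbb H_\alpha$. The basic example is the \emph{Pareto law}, with tail $t^{-\alpha}$, $t\ge1$. Take i.i.d.\ weights $U_{xy}=U_{yx}$, $1\le x\le y\le n$, with law $\cL$, choose $a_n$ such that $n\cL((a_n,\infty))\to1$, and set
\[
t_{xy}=\frac{U_{xy}}{a_n},\qquad \rho_x=\sum_{y}t_{xy},\qquad
K_{xy}=\frac{t_{xy}}{\rho_x},\qquad S_{xy}=\frac{t_{xy}}{\sqrt{\rho_x\rho_y}}.
\]
We disregard the exponentially unlikely event that a row sum vanishes. The reversible Markov kernel $K$ is conjugate to the symmetric matrix $S$. Let $\lambda_1,\dots,\lambda_n$ be their eigenvalues, and let $\psi_1,\dots,\psi_n$ be corresponding orthonormal eigenvectors of $S$.

The local limit of this network is the Poisson weighted infinite tree (PWIT). In this tree the conductances from each vertex to its children form an independent Poisson process with intensity $\Pi(dt)=\alpha t^{-\alpha-1}dt$. Let $\bS$ be the operator on the PWIT given by the same formula as $S$, and let $\mu_o$ be its spectral measure at the root $o$. Bordenave, Caputo and Chafa\"i \cite[Theorem 1.4]{BCC} proved that $\mu_K=n^{-1}\sum_j\delta_{\lambda_j}$ converges to the \emph{limiting spectral distribution} (LSD) $\wt\mu_\alpha=\E\mu_o$.

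The main question about heavy-tailed matrices concerns a finer scale. For L\'evy matrices, which have i.i.d.\ entries, Cizeau and Bouchaud \cite{CB} predicted an Anderson transition; see also \cite{TBT}. One part of the spectrum should have extended eigenvectors and the statistics of the Gaussian orthogonal ensemble (GOE), and another part localized eigenvectors and Poisson statistics. The localization question for sparse trap models has been studied numerically \cite{MKS}. We prove that both behaviors occur for $K$.

\subsubsection*{Regularity of the LSD}
The LSD of L\'evy matrices is absolutely continuous \cite[Theorem 1.6]{BCC}. No such statement was obtained there for $\wt\mu_\alpha$, and we need one to fix the local scale.

\begin{theorem}[Existence of a density]\label{th:ac}
For every $\alpha\in(0,1)$, the measure $\wt\mu_\alpha$ is absolutely continuous.
\end{theorem}

We denote its density by $\nu$. Theorem \ref{th:ac} is proved in Section \ref{sec:cross}. The matrix $K$ is not monotone in any weight and does not change when all weights are dilated, so the usual spectral averaging is unavailable. Instead we count the times at which an eigenvalue crosses a given level as one conductance varies. This requires a lower bound on the gradient of the eigenvalues, as in the work of Erd\H os and Hasler \cite{EH} on random magnetic fields.

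\subsubsection*{Local eigenvalue statistics}
For $z$ in the upper half-plane $\C_+$, put $r(z)=\langle\delta_o,(\bS-z)^{-1}\delta_o\rangle$. For almost every real $E$, the finite limit $r(E)=r(E+\ii0)$ exists a.s. Let $\Sigma$ be the set of $E\in(-1,1)$ for which this holds and
\[
\dP(\Im r(E)>0)>0 .
\]
We will see that this probability is then $1$. Thus $\Sigma$ is a.s.\ the essential support of the absolutely continuous part of $\mu_o$.

The \emph{local process} of $K$ at $E$ is
\[
\Xi_{n,E}=\sum_{j=1}^n\delta_{n(\lambda_j-E)}.
\]
We say that it converges to a point process $\Xi_E$ \emph{in measure on} a set $A$ if
\[
\int_A\bigl|\E F(\Xi_{n,E})-\E F(\Xi_E)\bigr|\,dE\longrightarrow0
\]
for every bounded function $F$ that is continuous for the vague topology. The absolute value is inside the integral, so this is convergence at fixed energy outside a set of energies of vanishing measure. Let $\Sine(a)$ be the bulk limit of the GOE, scaled to have intensity $a$.

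\begin{theorem}[GOE statistics, $\alpha\in(0,1)$]\label{th:goe}
Let $\alpha\in(0,1)$ and $\cL\in\mathbb H_\alpha$.
\begin{enumerate}
\item[(i)] The set $\Sigma$ contains almost every point of an open interval around $0$.
\item[(ii)] We have $\nu>0$ a.e.\ on $\Sigma$, and $\Xi_{n,E}$ converges to $\Sine(\nu(E))$ in measure on $\Sigma$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Poisson statistics, small $\alpha$]\label{th:poi}
Let $J=\{E:a\le|E|\le b\}$, where $0<a<b<1$. There is $\alpha_0(J)>0$ such that the following holds for the Pareto law with $\alpha<\alpha_0(J)$. We have $\Leb(J\cap\Sigma)=0$ and $\nu>0$ a.e.\ on $J$, and $\Xi_{n,E}$ converges in measure on $J$ to the Poisson process with intensity $\nu(E)$.
\end{theorem}

For small $\alpha$, the two behaviors therefore coexist in one matrix, each on a positive fraction of the spectrum.

The closest earlier results concern L\'evy matrices. Bordenave and Guionnet \cite{BG1,BG2} proved partial localization and delocalization. Aggarwal, Lopatto and Yau \cite{ALY} proved GOE statistics at fixed energy for symmetric entries close to a stable law. When $\alpha<1$, their result holds in a small interval around $0$ and for $\alpha$ outside a countable set. Aggarwal, Bordenave and Lopatto \cite{ABL} established a transition for the resolvent of the limiting operator. These works give neither GOE statistics on the whole absolutely continuous spectrum for $\alpha<1$, nor Poisson statistics in the bulk. They also rely on the stability of the law of the self-energy, which the row normalization in $K$ destroys. Bulk universality was recently proved for random regular graphs of fixed degree \cite{OAI,HHW}, where the limiting resolvent is deterministic; see also \cite{BH}.

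\subsubsection*{Eigenvectors}
The mass carried by the large coordinates of $\psi_j$ is
\[
m_j(L)=\sum_x\psi_j(x)^2\,\ind\{n\psi_j(x)^2>L\}.
\]
The next result shows that $\Sigma$ is exactly the extended phase, at least for Pareto weights.

\begin{theorem}[Extended and localized eigenvectors]\label{th:vec}
Let $\alpha\in(0,1)$, and let $A\subset(-1,1)$ be compact.
\begin{enumerate}
\item[(i)] If $\cL\in\mathbb H_\alpha$ and $A\subset\Sigma$, then
$\displaystyle\lim_{L\to\infty}\limsup_{n\to\infty}\E\frac1n\sum_{\lambda_j\in A}m_j(L)=0$.
\item[(ii)] If $\cL$ is Pareto and $A\cap\Sigma=\varnothing$, then
$\displaystyle\lim_{n\to\infty}\E\frac1n\sum_{\lambda_j\in A}(1-m_j(L))=0$ for every $L$.
\item[(iii)] In the setting of Theorem \ref{th:poi},
$\displaystyle\lim_{L\to\infty}\limsup_{n\to\infty}\E\frac1n\sum_{\lambda_j\in J}\min_{|I|\le L}\sum_{x\notin I}\psi_j(x)^2=0$.
\end{enumerate}
\end{theorem}

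\subsubsection*{Ideas of the proofs}
Section \ref{sec:law} shows that, on $\Sigma$, the resolvent of $S$ follows that of the tree down to every scale larger than $1/n$. We move the spectral parameter along a Brownian path and use an entropy identity to show that the resolvent stays put. The interplay of harmonicity and Jensen's inequality goes back to Aizenman, Sims and Warzel \cite{ASW}, and the weights in the entropy identity are of the type used in \cite{AS}.

Section \ref{sec:goe} proves universality without Dyson Brownian motion or loop equations. Planting a finite forest in the network does not change the limiting law of the spectrum. Because the eigenvectors are extended, suitable forests imitate Gaussian perturbations of finite rank. A local process that is invariant under all such perturbations can be computed from the matrix Cauchy law \cite{Hua,Br}. Related uses of Cauchy laws appear in \cite{BO,AW}.

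Section \ref{sec:loc} treats the localized phase. It uses fractional moments \cite{AM}, with a weight similar to that of \cite{ABL}. The level crossing formula takes the place of Minami's estimate \cite{Mi}.

We do not determine the set $\Sigma$, and we do not prove convergence at every energy. We expect Poisson statistics at almost every energy outside $\Sigma$, but prove them only in the range of Theorem \ref{th:poi}.

\section{The resolvent on the Poisson weighted infinite tree}\label{sec:tree}

\subsection{Notation and standard facts}
Let $T=(t_{xy})$, $D=\diag(\rho_x)$, and
\[
R(z)=(S-z)^{-1},\qquad G(z)=(T-zD)^{-1}=D^{-1/2}R(z)D^{-1/2}.
\]
An edge is \emph{$\delta$-heavy} if it is not a loop and its conductance exceeds $\delta$. The $\delta$-heavy edges form an Erd\H os--R\'enyi graph whose mean degree tends to $\delta^{-\alpha}$. The network seen from two vertices converges to two independent PWITs, jointly with the row sums and with the resolvent entries at fixed $z\in\C_+$ \cite[Proposition 2.6 and Theorems 2.2, 2.3, 2.8]{BCC}. Hence averages over vertices of bounded continuous functions of such local data converge in probability. We call this the \emph{local law of large numbers}.

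We use two facts from harmonic analysis. The first is the weak type inequality for the Hilbert transform: for a finite signed measure $\sigma$ and $\eta\ge0$,
\begin{equation}\label{eq:weak}
\Leb\Bigl\{E:\Bigl|\int\frac{\sigma(dx)}{x-E-\ii\eta}\Bigr|>L\Bigr\}\le \frac{C\|\sigma\|}{L}.
\end{equation}
Consequently, if $H$ is self-adjoint and $E$ is random with a bounded density, then
\begin{equation}\label{eq:half}
\E\bigl|\langle u,(H-E-\zeta)^{-1}v\rangle\bigr|^{1/2}\le C(\|u\|\|v\|)^{1/2},\qquad \Im\zeta\ge0,
\end{equation}
where $C$ depends only on the bound on the density.

For the second, let $Z$ be a planar Brownian motion started in $\C_+$, and let $\tau$ be a stopping time bounded by the hitting time of a lower horizontal line in $\C_+$. If $F:\C_+\to\C_+$ is holomorphic, then $\log F(Z)$ is a conformal local martingale whose imaginary part lies in $(0,\pi)$. By the Burkholder--Davis--Gundy inequalities, $\Delta=\log F(Z_\tau)-\log F(Z_0)$ satisfies
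\begin{equation}\label{eq:bm}
\E\Delta=0,\qquad \E|\Delta|^4\le C,\qquad \E[\Delta\Delta']=0 .
\end{equation}
Here $C$ is universal, and $\Delta'$ is the increment of any other such function, or of the same one.

\subsection{Recursive distributional equation}
Put $h(z)=-\rho_o/r(z)$. For a vertex $v\ne o$, let $t_v$ be the conductance to its parent, and let $h_v$ be the function $h$ of the PWIT formed by $v$ and its descendants. The Schur complement formula gives
\begin{equation}\label{eq:rde}
h=\sum_{k\ge1}\Bigl(zt_k-\frac{t_k^2}{h_k+zt_k}\Bigr),\qquad
\langle\delta_v,(\bS-z)^{-1}\delta_o\rangle=-\frac{\sqrt{\rho_o\rho_v}}{h}\prod_{w}\frac{t_w}{h_w+zt_w}.
\end{equation}
The sum runs over the children of the root, with $t_1>t_2>\cdots$. The product runs over the vertices $w\neq o$ of the path from $o$ to $v$.

For neighbors $x,y$, set the entries $(x,y)$ and $(y,x)$ of $\bS$ to zero, and let $\gamma_{x\to y}$ be the diagonal entry at $x$ of the resulting resolvent. Then $\gamma_{k\to o}=-\rho_k/(h_k+zt_k)$, and likewise for every directed edge.

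\begin{lem}[Negative moments]\label{le:neg}
Let $Q\subset\C_+$ be compact and $p>0$. On the set of $z\in\C_+$ with $|z|\le2$ and $\dP(h(z)\in Q)\ge p$, every moment of $1/\Im h(z)$ is bounded, and the laws of $h(z)$ are tight in $\C_+$.
\end{lem}

\begin{proof}
Each term of the sum in \eqref{eq:rde} has nonnegative imaginary part. This imaginary part is at least $ct_k^2$ when $t_k\le1$ and $h_k\in Q$. Thus $\E e^{-u\Im h}\le\exp(-c'u^{\alpha/2})$ for $u\ge1$, which bounds the moments. Tightness follows from $|h|\le2\rho_o+\sum_kt_k^2/\Im h_k$.
\end{proof}

If $E\in\Sigma$, the lemma applies to $E+\ii\eta$ for all small $\eta$. Hence $r(E)$ and all $\gamma_{x\to y}(E)$ lie in $\C_+$ a.s.

\subsection{A neighborhood of zero: Proof of Theorem \ref{th:goe}(i)}\label{sec:zero}

\begin{lem}[Uniqueness at zero]\label{le:uniq}
At most one law on $\C_+$ solves $h\stackrel d=-\sum_kt_k^2/h_k$.
\end{lem}

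\begin{proof}
Put $\beta=\alpha/2$ and write $h=b(c+\ii)$. The proof of Lemma \ref{le:neg} shows that $\E b^{-\beta}<\infty$. Let $\hat\dP$ and $\wt\dP$ be $\dP$ tilted by $b^{-\beta}$ and by $(\Im(-1/h))^\beta=b^{-\beta}(1+c^2)^{-\beta}$, respectively. By the mapping theorem, the points $y_k=t_k^2\Im(-1/h_k)$ form a Poisson process with intensity proportional to $y^{-\beta-1}dy$. Their marks $c_k$ are independent of it and i.i.d., with the law of $c$ under $\wt\dP$. The equation reads
\[
b=\sum_k y_k,\qquad c=-\sum_kp_kc_k,\qquad p_k=y_k/b .
\]
Tilting by $b^{-\beta}$ does not affect the marks, and the Mecke formula gives $\hat\E\sum_kp_k^a<\infty$ for $a>\beta$.

For $\beta<a\le1$, subadditivity shows that $\wt\E|c|^a<\infty$ implies $\hat\E|c|^a<\infty$, that is, $\wt\E|c|^{a+2\beta}<\infty$. Starting from $a=2\beta$, we obtain $\wt\E|c|<\infty$. Then
\[
\wt\E|c|\le\hat\E|c|\le\wt\E|c| .
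\]
The first inequality holds because $d\wt\dP/d\hat\dP$ decreases in $|c|$, and it is strict unless $|c|$ is constant. The second is the triangle inequality, and it is strict if $c$ takes both signs. So $c$ is constant and $c=-c=0$. Finally, $b$ is $\beta$-stable and the equation determines its scale \cite[Lemma 4.3]{BCC}.
\end{proof}

By Lemma \ref{le:neg}, if $z\to0$ along a sequence and the law of $h(z)$ converges to a law on $\C_+$, then we may pass to the limit in \eqref{eq:rde}. The limit solves the equation of Lemma \ref{le:uniq}.

We next show that $h(\ii\eta)$ is tight in $\C_+$ as $\eta\to0$. The tree is bipartite, so $h(\ii\eta)=\ii y$ with $y>0$, and
\[
y=\sum_kf(t_k,y_k),\qquad f(t,y)=\eta t+\frac{t^2}{y+\eta t}.
\]
For $\theta\ge1$ we have $f(\theta t,y)\le\theta^2f(t,y)$. Therefore $\Lambda(u)=-\log\E e^{-uy}$ satisfies $\Lambda(\theta^2u)\ge\theta^\alpha\Lambda(u)$. Define $a=a(\eta)$ by $\Lambda(1/a)=1$. Then $\Lambda(u/a)$ is at most $u^{\alpha/2}$ for $u\le1$ and at least $u^{\alpha/2}$ for $u\ge1$. So $y/a$ is tight and has bounded negative moments. If $a\to\infty$ along a sequence, then $y\le\eta\rho_o+\sum_k t_k^2/y_k\to0$ in probability. If $a\to0$, then $y\ge f(t_1,y_1)\to\infty$. Both are contradictions, and tightness follows.

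The solution $\pi_0$ therefore exists, and the L\'evy--Prokhorov distance $d(z)$ between $\pi_0$ and the law of $h(z)$ tends to $0$ along the imaginary axis. Choose $\kappa>0$ and a compact $Q\subset\C_+$ such that $d(z)\le\kappa$ implies $\dP(h(z)\in Q)\ge1/2$. By the two lemmas, $d$ cannot equal $\kappa$ along a sequence tending to $0$. Being continuous, $d$ stays below $\kappa$ on a half-disc centered at $0$. Thus $\dP(h(E)\in Q)\ge1/2$ for almost every $E$ in its diameter. \qed

\section{Level crossings: Proof of Theorem \ref{th:ac}}\label{sec:cross}

Since $\wt\mu_\alpha$ depends only on $\alpha$, we take $\cL$ to be Pareto. The spectrum is then a.s.\ simple, because its discriminant is a rational function of the weights that does not vanish for a path. Put $f_j=D^{-1/2}\psi_j$. For an edge $e=\{x,y\}$ with $x\ne y$, first order perturbation theory gives
\[
v_{j,e}:=\Bigl|t_e\frac{\partial\lambda_j}{\partial t_e}\Bigr|=t_e\bigl|Q_{\lambda_j}(f_j(x),f_j(y))\bigr|,\qquad Q_\lambda(a,b)=2ab-\lambda(a^2+b^2).
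\]
Let $V_j$ be the sum of $v_{j,e}$ over the $\delta$-heavy edges $e$.

Let $M(z)$ be the block of $G(z)$ on $\{1,2\}$. Replacing $t_{12}$ by $t$ multiplies $\det(T-zD)$ by
\begin{equation}\label{eq:det}
\det\bigl(I+(t-t_{12})B(z)M(z)\bigr),\qquad B(z)=\begin{pmatrix}-z&1\\1&-z\end{pmatrix}.
\end{equation}
Let $\mathcal R(\lambda)$ be the set of $t>\delta$ for which $\lambda$ is an eigenvalue of the modified network. By \eqref{eq:det}, it has at most two elements for almost every $\lambda$. For large $n$, the density of $t_{12}$ on $(\delta,\infty)$ is $\alpha t^{-\alpha-1}/n$. The change of variables $t\mapsto\lambda_j$ and exchangeability give the \emph{crossing formula}
\begin{equation}\label{eq:cross}
\E\sum_jV_j\,H(\lambda_j)=\frac{n-1}2\,\E\int d\lambda\sum_{t\in\mathcal R(\lambda)}\alpha t^{-\alpha}H^t(\lambda).
\end{equation}
Here $H\ge0$ is any function of the unlabeled network and of one of its eigenvalues, and $H^t$ is its value for the modified network.

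\begin{lem}[Most eigenvalues move]\label{le:move}
For every compact $J\subset(-1,1)\setminus\{0\}$,
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\,\E\#\{j:\lambda_j\in J,\ V_j\le\delta\}=0 .
\]
\end{lem}

\begin{proof}
For $\lambda\in J$ we have, with $C=C(J)$,
\begin{equation}\label{eq:Q}
b^2\le C\bigl(a^2+|Q_\lambda(a,b)|\bigr),\qquad a^2\le C\bigl(|Q_\lambda(a,b)|+(b-\lambda a)^2\bigr).
\end{equation}
The second bound uses $Q_\lambda(a,\lambda a)=\lambda(1-\lambda^2)a^2$.

Call a vertex $y$ \emph{good} if $K_{yy'}>1-\kappa$ and $t_{yy'}>1$ for some $y'\ne y$, where $\kappa<1/2$ will be chosen. If $Kf=\lambda f$ and $y$ is good, the Cauchy--Schwarz inequality gives
\[
(f(y')-\lambda f(y))^2\le 8\kappa\sum_{x}K_{yx}\bigl(f(y)^2+f(x)^2\bigr).
\]
Insert this in the second bound of \eqref{eq:Q}, and apply the first bound to the heavy neighbors of $y$. For $\kappa=\kappa(J)$ small, the terms $f(y)^2$ on the right can be absorbed. For $\delta<1$ and $\lambda_j\in J$ we get
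\begin{equation}\label{eq:good}
\psi_j(y)^2\le C\sum_{x:\,xy\text{ heavy}}v_{j,xy}+C\sum_{x:\,xy\text{ not heavy}}t_{xy}f_j(x)^2 .
\end{equation}

Let $\mathcal B$ be the set of indices in the statement. Put $q_x=\sum_{j\in\mathcal B}\psi_j(x)^2\le1$ and $w_e=\sum_{j\in\mathcal B}v_{j,e}$. Then $|\mathcal B|=\sum_xq_x$ and $\sum_{e\text{ heavy}}w_e\le\delta n$. Since $\sum_jf_j(x)^2=1/\rho_x$, the bound \eqref{eq:good} yields
\[
\frac1n\sum_{y\text{ good}}q_y\le2C\delta+\frac Cn\sum_x\ \sum_{y:\,xy\text{ not heavy}}K_{xy}.
\]
The expectation of the right side vanishes as $n\to\infty$ and then $\delta\to0$.

Fix $L$, and call $x$ \emph{covered} if it has a good neighbor $y$ with $t_{xy}>1/L$ and $\rho_x,\rho_y<L$. In that case $q_x\le CL^2(q_y+w_{xy})$ by \eqref{eq:Q}. Each $y$ covers at most $L^2$ vertices. So the covered vertices make a vanishing contribution to $\E|\mathcal B|/n$ in the same limit. The root of the PWIT a.s.\ has a good child, so the limiting fraction of uncovered vertices tends to $0$ as $L\to\infty$.
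\end{proof}

For an open set $O\subset J$, formula \eqref{eq:cross} gives $\E\sum_jV_j\ind_O(\lambda_j)\le n\alpha\delta^{-\alpha}\Leb(O)$. By Lemma \ref{le:move},
\[
\wt\mu_\alpha(O)\le\alpha\delta^{-1-\alpha}\Leb(O)+\eps(\delta),
\]
where $\eps(\delta)\to0$ as $\delta\to0$, independently of $O$. So $\wt\mu_\alpha$ is absolutely continuous away from $\{0,\pm1\}$.

There is no atom at $0$, because $r(\ii\eta)$ is tight by Section \ref{sec:zero}. Finally, suppose that $\bS\psi=\pm\psi$ with $\psi\in\ell^2$. Then $f=\rho^{-1/2}\psi$ satisfies $\sum t_{xy}(f(x)\mp f(y))^2=0$, so $|f|$ is constant. Since $\sum_x\rho_x=\infty$, this forces $\psi=0$. \qed

\section{The resolvent at small scales}\label{sec:law}

\subsection{A local law on the absolutely continuous spectrum}
In this section and the next, $\cL\in\mathbb H_\alpha$ is arbitrary. Random energies are always independent of the network.

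\begin{prop}[Local law]\label{pr:law}
Let $E$ be uniform on $\Sigma$, and let $\eta_n\to0$ with $n\eta_n\to\infty$. Then
\[
\lim_{\eta\to0}\limsup_{n\to\infty}\E\bigl[|R_{11}(E+\ii\eta_n)-R_{11}(E+\ii\eta)|\wedge1\bigr]=0 .
\]
\end{prop}

\begin{proof}
By exhaustion, we may take $E$ uniform on a subset of $\Sigma\setminus\{0\}$ at every point of which the mean of $\Im r\wedge1$ is at least $4\eps$, for some $\eps>0$. Start an independent Brownian motion $Z$ at $Z_0=E+\ii\eta$, and let $\sigma$ be its hitting time of the line $\Im z=\eta_n$. Put
\[
d(z)=\frac1n\sum_x|R_{xx}(z)-R_{xx}(Z_0)|\wedge1 .
\]
Let $\tau$ be the minimum of $\sigma$ and the first time at which $d(Z)=\eps$. It suffices to prove
\begin{equation}\label{eq:goal}
\lim_{\eta\to0}\limsup_{n\to\infty}\E\,d(Z_\tau)=0 .
\end{equation}
Indeed, it then follows that $\dP(\tau<\sigma)\to0$, so \eqref{eq:goal} also holds with $\sigma$ in place of $\tau$. Moreover, $E'=\Re Z_\sigma$ is $E$ plus an independent Cauchy variable of scale $\eta-\eta_n$. Its law approaches that of $E$ in total variation, and $r(E'+\ii\eta)-r(E+\ii\eta)\to0$ in probability by the existence of nontangential limits.

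Suppose that \eqref{eq:goal} fails along a sequence of pairs $(\eta,n)$. We may let $n$ grow so fast that local convergence and the local law of large numbers apply at height $\eta$.

\smallskip
\emph{Step 1: passage to the limit.} For an edge $\{x,y\}$, let $\wt R$ be the resolvent of $S$ with the entries $(x,y)$ and $(y,x)$ set to zero, and put $\gamma_{x\to y}=\wt R_{xx}$. Mark the network with the values of $R_{xx}$ and $\gamma_{x\to y}$ at $Z_0$ and at $Z_\tau$.

Conditionally on the network, \eqref{eq:half} holds at $Z_\sigma$. By subharmonicity it also holds at $Z_\tau$ and $Z_0$. So the marks are tight. Along a subsequence, the marked network converges locally, jointly with $E$, to the PWIT with marks $r_x^a$ and $\gamma^a_{x\to y}$. Here $a=0$ refers to $Z_0$ and $a=1$ to $Z_\tau$. The limit satisfies the mass transport principle \cite{AL}.

The marks with $a=0$ are the boundary values at $E$ on the tree, and they lie in $\C_+$. By \eqref{eq:bm}, the marks with $a=1$ are nonzero, and the increments
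\[
\Delta_{x\to y}=\log\gamma^1_{x\to y}-\log\gamma^0_{x\to y}
\]
satisfy \eqref{eq:bm} conditionally on $E$ and the tree.

\smallskip
\emph{Step 2: the cavity equations.} We claim that both families of marks satisfy
\begin{equation}\label{eq:cav}
-\frac1{r_x}=E+\sum_{y\sim x}\bS_{xy}^2\gamma_{y\to x},\qquad
-\frac1{\gamma_{x\to w}}=E+\sum_{y\sim x,\,y\ne w}\bS_{xy}^2\gamma_{y\to x}.
\end{equation}
The series are limits in probability, as $\delta\to0$, of sums over $\delta$-heavy edges.

We first show that $\wt R_{12}(Z_\sigma)\to0$ in probability when the edge $\{1,2\}$ is conditioned to be $\delta$-heavy. Couple this network with the unconditioned one so that they differ only on that edge. Let $M$ be the block on $\{1,2\}$ of the unconditioned $G$, and let $\wt M$ be that of the conditioned $D^{-1/2}\wt RD^{-1/2}$. The Schur complement formula gives $(M^{-1})_{12}-(\wt M^{-1})_{12}=t_{12}$, the unconditioned conductance. Hence
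\[
\wt M_{12}=\det\wt M\,\Bigl(\frac{M_{12}}{\det M}+t_{12}\Bigr).
\]
Here $t_{12}\to0$ in probability, $\det\wt M$ is tight, and $1/(M_{11}M_{22})$ is tight by \eqref{eq:bm}. Moreover $M_{12}\to0$, by exchangeability and the Ward identity $\sum_y|R_{1y}|^2=\Im R_{11}/\eta_n$. Thus $\wt R_{12}(Z_\sigma)\to0$. By \eqref{eq:half}, $\E|\wt R_{12}|^{1/4}\to0$ at $Z_\sigma$, and by subharmonicity the same holds at $Z_\tau$ and $Z_0$.

In the limit, the resolvent identity relating $R$ and $\wt R$ becomes
\begin{equation}\label{eq:theta}
R_{yx}=-\bS_{xy}\gamma_{y\to x}r_x,\qquad r_x=\frac{\gamma_{x\to y}}{1-\theta_{xy}},\qquad
\theta_{xy}:=\bS_{xy}^2\gamma_{x\to y}\gamma_{y\to x}.
\end{equation}
Now use the identity $\sum_yS_{xy}R_{yx}=1+zR_{xx}$. The edges that are not $\delta$-heavy contribute $\langle u,R\delta_x\rangle$, where $\|u\|^2$ is at most the sum of $K_{xy}$ over these edges. By \eqref{eq:half}, this contribution vanishes as $\delta\to0$. This proves \eqref{eq:cav}.

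\smallskip
\emph{Step 3: all marks lie in $\C_+$.} Since $d(Z_\tau)\le\eps$, with high probability at least $\eps n$ vertices have $\Im R_{xx}(Z_\tau)\ge\eps$. Suppose that $q=\dP(\Im r^1_o=0)>0$. For any $\kappa\in(0,\eps)$ and large $n$, with probability at least $q/3$ there are at least $qn/3$ vertices with $\Im R_{xx}(Z_\tau)<\kappa$.

By a Chernoff bound and a union bound, there is $\delta=\delta(q,\eps)$ such that, with high probability, any two disjoint sets of sizes at least $\eps n$ and $qn/3$ are joined by at least $n$ $\delta$-heavy edges. Pass to the limit and let $\kappa\to0$. With positive probability, we find an edge with $\Im r^1_o=0$ and $\Im r^1_y\ge\eps$. This is impossible: if $r_o$ is real, then so are $\gamma_{y\to o}$ and $\gamma_{o\to y}$ by \eqref{eq:cav}, and so is $r_y$ by \eqref{eq:theta}. Hence a.s.\ $\Im r_x^1>0$ for all $x$.

Next suppose that some $\gamma^1_{y\to x}$ is real, and let $v\ne x$ be a neighbor of $y$. By \eqref{eq:cav}, $\gamma^1_{v\to y}$ is real, and hence so is $\gamma^1_{u\to v}$ for all $u\ne y$. Since $\Im r_v^1>0$, the vertex $y$ is the unique neighbor of $v$ with $\Im\gamma^1_{y\to v}>0$. Let every vertex that has a unique such neighbor send it unit mass. Then $y$ receives infinite mass, so this event has probability zero by the mass transport principle.

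\smallskip
\emph{Step 4: the entropy identity.} For each family put
\[
b_{y\to x}=\bS_{xy}^2\Im\gamma_{y\to x},\qquad b_x=\sum_yb_{y\to x},\qquad
p_x(y\,|\,w)=\frac{b_{y\to x}}{b_x-b_{w\to x}}\quad(y\ne w).
\]
By \eqref{eq:cav}, $|r_x|b_x\le1$ and $b_{x\to w}=\bS_{xw}^2|\gamma_{x\to w}|^2(b_x-b_{w\to x})$. Together with \eqref{eq:theta}, this shows that
\[
|r_x|^2\,b_{w\to x}(b_x-b_{w\to x})=\frac{b_{w\to x}b_{x\to w}}{\bS_{xw}^2|1-\theta_{xw}|^2}
\]
is symmetric in $x$ and $w$.

Weight each ordered pair $y\ne w$ of neighbors of the root by $|r^0_o|^2b^0_{y\to o}b^0_{w\to o}$. This defines a finite measure $\mathbb Q$ on marked trees with such a pair. By the symmetry above and mass transport, the marked tree has the same $\mathbb Q$-law when seen from $y\to o$ and from $o\to w$. For $\beta=\log(b^1/b^0)$ we have
\begin{equation}\label{eq:ent}
\beta_{o\to w}-\beta_{y\to o}=2\Re\Delta_{o\to w}+\log\frac{p_o^0(y\,|\,w)}{p_o^1(y\,|\,w)}.
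\end{equation}
The first term on the right is $\mathbb Q$-integrable with integral $0$, by Step 1. Under $\mathbb Q$, the conditional law of $y$ is $p_o^0(\cdot\,|\,w)$. So the second term has an integrable negative part, and its conditional mean is a relative entropy.

The left side of \eqref{eq:ent} is a difference of two variables with the same law, and its negative part is integrable. Truncating both variables shows that its integral is $0$. The relative entropy therefore vanishes, and $p^0=p^1$.

It follows that $\beta_{y\to x}$ does not depend on $y$; call it $\beta_x$. Then \eqref{eq:ent} reads $\beta_w-\beta_x=2\Re\Delta_{x\to w}$. So $\Delta_{x\to w}+\Delta_{w\to x}$ is purely imaginary. Its square has conditional mean zero by \eqref{eq:bm}, so it vanishes. Thus $\theta^1=\theta^0$ on every edge. Finally, \eqref{eq:cav} and \eqref{eq:theta} give
\[
Er_o=-1-\sum_{w}\frac{\theta_{ow}}{1-\theta_{ow}}.
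\]
Since $E\ne0$, we conclude that $r_o^1=r_o^0$. This contradicts the failure of \eqref{eq:goal}.
\end{proof}

\subsection{Extended eigenvectors: Proof of Theorem \ref{th:vec}(i)}
We first show that
\begin{equation}\label{eq:dos}
\pi\nu(E)=\E\Im r(E)>0\qquad\text{for almost every }E\in\Sigma .
\end{equation}
By Lemma \ref{le:neg} and the bound $|r|\le\rho_o/\Im h$, the variables $\ind\{\rho_o\le L\}\,r(E+\ii\eta)$ are uniformly integrable as $\eta\to0$. Hence the measure $\E[\ind\{\rho_o\le L\}\mu_o]$ has density $\pi^{-1}\E[\ind\{\rho_o\le L\}\Im r(E)]$ a.e.\ on $\Sigma$. Letting $L\to\infty$ gives \eqref{eq:dos}.

Write $Y_\eta(E)=\Im R_{11}(E+\ii\eta)$ and $A^\eps=A+[-\eps,\eps]$. Let $P_\eta$ be the Poisson kernel.

\begin{lem}[Uniform integrability]\label{le:ui}
Let $A\subset\Sigma$ be compact, and let $\eps_n\to0$.
\begin{enumerate}
\item[(i)] If $\eta_n\to0$ and $n\eta_n\to\infty$, then $n^{-1}\Im\tr R(E+\ii\eta_n)\to\pi\nu(E)$ in $L^1(\dP\otimes dE)$ on $A$.
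\item[(ii)] For every $y>0$, the functions $Y_{y/n}\ind_{A^{\eps_n}}$ are uniformly integrable for $\dP\otimes dE$.
\end{enumerate}
\end{lem}

\begin{proof}
Weak convergence of $\E\mu_K$, Theorem \ref{th:ac} and \eqref{eq:dos} give
\[
\limsup_n\int_{A^{\eps_n}}\E Y_{\eta_n}\le\pi\wt\mu_\alpha(A)=\int_A\E\Im r .
\]
Proposition \ref{pr:law} gives $\int_A\E[Y_{\eta_n}\wedge L]\to\int_A\E[\Im r\wedge L]$ for every $L$. Subtracting, we see that $Y_{\eta_n}\ind_{A^{\eps_n}}$ is uniformly integrable. Part (i) now follows by truncation from Proposition \ref{pr:law} and the local law of large numbers.

For (ii), let $L_n\to\infty$ with $L_n\le\sqrt n$, and take $\eta_n=L_n/n$. If $Y_{y/n}(E)>L_n^2$, then comparison of Poisson kernels gives $Y_{\eta_n}>cL_n$ on $[E-\eta_n,E+\eta_n]$, with $c=c(y)$. Since $Y_{\eta_n}=P_{\eta_n-y/n}*Y_{y/n}$, we get
\[
\int_{A^{\eps_n}}Y_{y/n}\ind\{Y_{y/n}>L_n^2\}\le2\int_{A^{\eps_n+\eta_n}}Y_{\eta_n}\ind\{Y_{\eta_n}>cL_n\}.
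\]
The expectation of the right side tends to $0$, however slowly $L_n$ grows.
\end{proof}

If $n\psi_j(1)^2>L$, then $Y_{1/n}>L/2$ within distance $1/n$ of $\lambda_j$. Therefore
\[
\sum_{\lambda_j\in A}\psi_j(1)^2\ind\{n\psi_j(1)^2>L\}\le\frac2\pi\int_{A^{1/n}}Y_{1/n}\ind\{Y_{1/n}>L/2\}.
\]
Theorem \ref{th:vec}(i) follows from Lemma \ref{le:ui}(ii) and exchangeability. \qed

\section{GOE statistics: Proof of Theorem \ref{th:goe}(ii)}\label{sec:goe}

\subsection{Microscopic limits}
By Lusin's theorem, it suffices to work on a compact set $A\subset\Sigma\setminus\{0\}$ of positive measure on which $\nu$ is continuous. Let $E_n\in A$ be random energies with uniformly bounded densities. The convergence in probability and uniform integrability obtained in Section \ref{sec:law} remain valid for $E_n$. Put $\xi_j=n(\lambda_j-E_n)$ and $\Xi_n=\sum_j\delta_{\xi_j}$, and for $w\in\C_+$ let
\[
s_n(w)=\sum_j\frac1{\xi_j-w},\qquad M_n(w)=\bigl(R_{xy}(E_n+w/n)\bigr)_{x,y\le p}.
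\]
By \eqref{eq:half}, these Herglotz functions are tight for locally uniform convergence. Pass to a subsequence along which $(E_n,s_n,M_n,\rho_1,\dots,\rho_p)$ converges in law to $(E,s,M,\rho_1,\dots,\rho_p)$, for every $p$. Then $\Xi_n$ converges jointly to a point process $\Xi$, whose points we also call $\xi_j$. We will prove:
\begin{equation}\label{eq:claim}
\text{given $E$, the law of $\Xi$ is $\Sine(\nu(E))$.}
\end{equation}
This implies the theorem. Indeed, suppose that the set of $E\in A$ where $\E F(\Xi_{n,E})-\E F(\Sine(\nu(E)))>\eps$ has measure bounded below along a subsequence. Taking $E_n$ uniform on this set contradicts \eqref{eq:claim}. The same applies to $-F$.

Since $E_n$ has a bounded density, the intensity of $\Xi_n$ is bounded. In particular,
\begin{equation}\label{eq:far}
\E\sum_{|\xi_j|>L}\xi_j^{-2}\le C/L .
\end{equation}
The same holds for the local process of any symmetric $n\times n$ matrix independent of $E_n$. Hence $\Im s(w)=\sum_j\Im(\xi_j-w)^{-1}$. Lemma \ref{le:ui}(i) and a diagonal argument give
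\begin{equation}\label{eq:dens}
\Im s(\ii L)\to\pi\nu(E)\qquad\text{in probability as }L\to\infty .
\end{equation}
In particular, $\Xi$ is infinite. Similarly, by Proposition \ref{pr:law} and the Ward identity, $\Im M(\ii L)$ is positive definite with probability tending to $1$. By the minimum principle, a.s.\ $\Im M(w)$ is positive definite for all $w$.

Thus $\det(I+CM(w))\ne0$ for every real symmetric $p\times p$ matrix $C$. Let $\Xi[C]$ be the point process that represents the Herglotz function
\begin{equation}\label{eq:pert}
s(w)-\partial_w\log\det(I+CM(w)).
\end{equation}
It is continuous in $C$, and it is the limit of the local process of $S+(C\oplus0)$ at $E_n$.

\subsection{Planting a forest}
Let $\cF$ be a forest with positive conductances and no isolated vertex. Its vertices are the \emph{ports} $1,\dots,p$ and at least two new \emph{inner} vertices, and no edge joins two ports. Glue $\cF$ to the network along the ports. Let $\Xi_n^\cF$ be the local process at $E_n$ of the resulting Markov kernel, still on the scale $1/n$. The next lemma is proved in Appendix \ref{app:plant}.

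\begin{lem}[Planting is invisible]\label{le:plant}
Let $\varphi>0$ and $F_0$ be bounded and continuous, let $g\ge0$ be smooth with compact support, and put $F(E,\Xi)=F_0(E)e^{-\Xi(g)}$. With the row sums $\rho_x$ computed before gluing,
\[
\E\bigl[\varphi(\rho_1,\dots,\rho_p)F(E_n,\Xi^\cF_n)\bigr]-\E\varphi(\rho_1,\dots,\rho_p)\,\E F(E_n,\Xi_n)\longrightarrow0 .
\]
\end{lem}

\begin{prop}[Sparse perturbations]\label{pr:sparse}
Let $p=km$, and let $c_1,\dots,c_k$ be nonzero reals. Let $C$ be block diagonal with $k$ blocks of size $m$, where all entries of block $a$ equal $c_a/m$. Then $(E,\Xi[C])$ has the law of $(E,\Xi)$.
\end{prop}

\begin{proof}
We use one tree for each block. An inner vertex, the hub, is joined to each port $x$ of the block by a conductance $\tau_x$. A leaf is attached to each of these ports by a conductance $\ell_x$, and one more leaf is attached to the hub by a conductance $\ell_0$.

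Eliminate the inner vertices by the Schur complement formula. The matrix $T-zD$ of the glued network becomes that of the original network plus a matrix $C_\cF(z)$ on the ports. Each block of $C_\cF(z)$ equals
\begin{equation}\label{eq:gadget}
\diag\bigl(\ell_x(z^{-1}-z)-z\tau_x\bigr)-\frac{\tau\tau^{\top}}{\ell_0(z^{-1}-z)-z\sum_x\tau_x}.
\end{equation}
Almost surely, $E$ is neither a pole of $C_\cF$ nor a zero of the determinant of the eliminated block. So $\Xi_n^\cF$ converges to $\Xi[\hat C]$, where $\hat C_{xy}=C_\cF(E)_{xy}/\sqrt{\rho_x\rho_y}$.

By Lemma \ref{le:plant}, the law of $\Xi[\hat C]$ given $(E,\rho_1,\dots,\rho_p)$ is the law of $\Xi$ given $E$. This holds a.s.\ for all rational conductances at once. By continuity, it holds for all conductances for which \eqref{eq:gadget} is finite at $E$. We may therefore choose them as functions of $(E,\rho_1,\dots,\rho_p)$. In block $a$ take
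\[
\tau_x=\kappa\sqrt{\rho_x},\qquad \ell_x=\frac{E^2\tau_x}{1-E^2},\qquad
\ell_0=\frac{E^2\sum_x\tau_x-mE\kappa^2/c_a}{1-E^2}.
\]
These are positive for small $\kappa>0$. At $z=E$, the diagonal term in \eqref{eq:gadget} vanishes and the denominator is $-m\kappa^2/c_a$. Hence $\hat C=C$.
\end{proof}

\subsection{Gaussian perturbations}

\begin{prop}[Gaussian perturbations]\label{pr:gauss}
Let $\Phi$ be an independent $n\times k$ matrix with i.i.d.\ $N(0,1/n)$ entries, and let $C$ be a real symmetric $k\times k$ matrix. Then $E_n$ and the local process of $S+\Phi C\Phi^{\top}$ at $E_n$ converge jointly in law to $(E,\Xi)$.
\end{prop}

\begin{proof}
By rotation invariance we may assume that $C=\diag(c_a)$, and we may drop the zero entries. For any $n\times k$ matrix $\Phi$, put $\chi_j=\sqrt n\,\Phi^{\top}\psi_j$ and
\begin{equation}\label{eq:N}
N_n(w)=\Phi^{\top}R(E_n+w/n)\Phi=s_n(w)I+\sum_j\frac{\chi_j\chi_j^{\top}-I}{\xi_j-w}.
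\end{equation}
For Gaussian $\Phi$, the $\chi_j$ are i.i.d.\ standard Gaussian vectors. By \eqref{eq:far}, $N_n$ converges to the function $N$ given by the same formula in terms of $s$ and $\Xi$. Since $\Xi$ is infinite, $\Im N$ is positive definite. The perturbed process therefore converges to the process represented by $s-\partial_w\log\det(I+CN)$.

Now let the columns of $\Phi$ be $m^{-1/2}\sum_{l\le m}\delta_{x_{a,l}}$, for i.i.d.\ uniform vertices $x_{a,l}$. By exchangeability, this is the perturbation of Proposition \ref{pr:sparse}, up to an event of vanishing probability. It thus suffices to show that $(E_n,s_n,N_n)$ converges in law to $(E,s,N)$ for this choice too, as $n\to\infty$ and then $m\to\infty$. By Vitali's theorem, it is enough to consider $w=\ii y$ with $y>0$. By \eqref{eq:half}, we may subtract from each $\delta_{x_{a,l}}$ its mean, a vector of norm $n^{-1/2}$.

Condition on the network and on $E_n$, and fix $L$. For each $a$, the vector $(\chi_{j,a})_{|\xi_j|\le L}$ is a normalized sum of $m$ i.i.d.\ centered vectors. Their covariance is $\delta_{jj'}-\bar\psi_j\bar\psi_{j'}$, where $\bar\psi_j=n^{-1/2}\sum_x\psi_j(x)$. Since $\sum_j\bar\psi_j^2=1$, averaging over $E_n$ gives $\E\sum_{|\xi_j|\le L}\bar\psi_j^2=O(L/n)$. Lindeberg's condition follows from Lemma \ref{le:ui}(ii), because
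\[
\sum_{|\xi_j|\le L}n\psi_j(x)^2\le(1+L^2)\Im R_{xx}(E_n+\ii/n).
\]
So the $\chi_j$ with $|\xi_j|\le L$ are asymptotically i.i.d.\ standard Gaussian.

It remains to show that the part $|\xi_j|>L$ of the sum in \eqref{eq:N} is small for large $L$. Expand $\chi_j\chi_j^\top$ over pairs of samples. In each entry, the pairs of distinct samples contribute a centered term with conditional variance at most $2\sum_{|\xi_j|>L}\xi_j^{-2}$. This is small by \eqref{eq:far}.

The remaining terms, including $-I$, are diagonal. Their sum over $|\xi_j|\le L$ tends to $0$ by the law of large numbers and uniform integrability. Up to $o(1)$, their sum over all $j$ in entry $(a,a)$ is $\mathcal D(E_n)$, where
\[
\mathcal D(E)=\frac1m\sum_{l\le m}R_{x_{a,l}x_{a,l}}(E+\ii y/n)-\frac1n\tr R(E+\ii y/n).
\]
We show that $\mathcal D\to0$ in measure on $A$. By Lemma \ref{le:ui}(ii), $\E\int_A|\Im\mathcal D|\to0$. The same lemma shows that $\limsup_n\E\int_{A^\eps\setminus A}|\Im\mathcal D|$ tends to $0$ with $\eps$, uniformly in $m$. Now $\Re\mathcal D$ is the Hilbert transform of $\Im\mathcal D$. By \eqref{eq:weak}, the contribution of $A^\eps$ to this transform is small in measure. At a point of $A$, the contribution of the complement of $A^\eps$ is an average of $m$ conditionally independent centered variables bounded by $2/\eps$. It tends to $0$ as $m\to\infty$.
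\end{proof}

\subsection{Identification of the limit}
Let $\cC_m$ denote the standard $m\times m$ Cauchy matrix. Its properties are recalled in Appendix \ref{app:cauchy}. Fix $m\le k$. Let $\Phi$ and $\Psi$ be independent Gaussian matrices as above, with $k$ and $m$ columns. With an independent $\cC_k$, put
\[
S'=S+\Phi\,\cC_k\Phi^{\top},\qquad X=\Psi^{\top}(S'-E_n)^{-1}\Psi .
\]
We compute the law of $X$ in two ways.

First, apply Proposition \ref{pr:gauss} conditionally on $\cC_k$, and expand $X$ as in \eqref{eq:N}. As $n\to\infty$, jointly with $E_n$,
\begin{equation}\label{eq:X}
X-\frac1n\tr(S'-E_n)^{-1}\,I\ \stackrel d\longrightarrow\ X_m:=\sum_j\frac{\chi_j\chi_j^{\top}-I}{\xi_j},
\end{equation}
where the $\chi_j$ are i.i.d.\ standard Gaussian vectors in $\mathbb R^m$. The limit does not depend on $k$. The subtracted scalar is tight, uniformly in $n$, $k$ and $m$, by \eqref{eq:half}.

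Second, condition on everything except $\cC_k$. Let $\Gamma=(\Psi\ \Phi)^{\top}(S-E_n)^{-1}(\Psi\ \Phi)$, with blocks indexed by $1$ for $\Psi$ and $2$ for $\Phi$. The Woodbury identity gives
\[
X=\Gamma_{11}-\Gamma_{12}(\cC_k^{-1}+\Gamma_{22})^{-1}\Gamma_{21}.
\]
Since $\Gamma_{21}$ has rank $m$ a.s., Lemma \ref{le:cauchy} shows that the conditional law of $X$ is $\Cau(B)$, where
\[
B=\Gamma_{11}-\Gamma_{12}(\ii+\Gamma_{22})^{-1}\Gamma_{21}.
\]
For each real $u\neq0$, the variable $u^\top Xu$ is conditionally Cauchy with parameter $u^\top Bu$. So the tightness of $X$ implies that $B$ is tight as $n\to\infty$ and then $k\to\infty$.

By the Schur complement formula, $(I-\ii B)^{-1}$ is the $m\times m$ corner of $(I-\ii\Gamma)^{-1}$. The latter matrix has norm at most $1$, and its law is invariant under conjugation by $O(k+m)$. Its corner therefore differs from a scalar matrix by $O(mk^{-1/2})$ in $L^2$. Since $B$ is tight, $B$ is itself asymptotically scalar.

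Let $n\to\infty$ and then $k\to\infty$ along subsequences, and compare the two computations. We obtain real random variables $a_m$ and $b_m\ge0$ such that
\begin{equation}\label{eq:id}
(E,X_m)\stackrel d=(E,\ a_mI+b_m\cC_m),\qquad \cC_m\text{ independent of }(E,a_m,b_m).
\end{equation}
The law of the $(1,1)$ entry of $X_m$ does not depend on $m$, so $(a_m,b_m)$ is tight. Let $b$ be a subsequential limit of $b_m$, jointly with $E$.

Divide \eqref{eq:id} by $m$, and let $m\to\infty$. The vectors $\chi_j/\sqrt m$ with $|\xi_j|\le L$ become orthonormal. The other terms of $X_m/m$ have conditional mean square Hilbert--Schmidt norm at most $2\sum_{|\xi_j|>L}\xi_j^{-2}$. Hence, away from $0$, the spectrum of $X_m/m$ converges to $\{1/\xi_j\}$. By Lemma \ref{le:cauchy}(iii), the spectrum on the right side converges to $\{b/\xi:\xi\in\Sine(1/\pi)\}$.

So, given $E$, the process $\Xi$ is a mixture of the processes $\Sine(b/\pi)$. For such a mixture, $\Im s(\ii L)\to b$ in probability. By \eqref{eq:dens}, $b=\pi\nu(E)$. This proves \eqref{eq:claim}. \qed

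\section{The localized phase}\label{sec:loc}

In this section $\cL$ is Pareto.

\subsection{Outside the absolutely continuous spectrum: Proof of Theorem \ref{th:vec}(ii)}
Since $\wt\mu_\alpha$ has no atom, we may assume that $0\notin A$. Jensen's inequality gives $P_\eta*(Y_{1/n}\wedge1)\le Y_{\eta+1/n}\wedge1$. Hence
\[
\int_AY_{1/n}\wedge1\le\int_AY_{\eta+1/n}\wedge1+\|\ind_A-P_\eta*\ind_A\|_1 .
\]
Take expectations, and let $n\to\infty$ and then $\eta\to0$. We find that $\Upsilon(E)=n^{-1}\sum_x\Im R_{xx}(E+\ii/n)\wedge1$ satisfies $\E\int_{A^{1/n}}\Upsilon\to0$.

Suppose that $\lambda_j\in A$ and $1-m_j(L)\ge\eps$. Then at least $\eps n/(2L)$ vertices have $n\psi_j(x)^2\ge\eps/2$. So $\Upsilon\ge c(\eps,L)>0$ within distance $1/n$ of $\lambda_j$. Call an eigenvalue \emph{crowded} if more than $N$ eigenvalues lie within distance $2/n$ of it. For fixed $N$, the expected number of such $\lambda_j$ that are not crowded is therefore $o(n)$.

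Changing $t_{12}$ changes the inertia of $T-ED$ by at most $2$. So if $\lambda$ is crowded in the modified network, the original network has at least $N-4$ eigenvalues within distance $2/n$ of $\lambda$. The set of such $\lambda$ has measure at most $4/(N-4)$. By \eqref{eq:cross}, the expected number of crowded eigenvalues with $V_j>\delta$ is at most $4n\delta^{-1-\alpha}/(N-4)$. Let $N\to\infty$ and then $\delta\to0$, and use Lemma \ref{le:move}. \qed

\subsection{Decay on the tree}
Fix $J$ as in Theorem \ref{th:poi}. Put $\omega(t)=4(1\vee t^{-2\alpha})$, and let $W(v)$ be the product of $\omega(t_e)$ along the path from $o$ to $v$. Since $\int\omega^{-1}d\Pi=1/2$, we have $\E\sum_v1/W(v)=2$.

\begin{lem}[Fractional moments]\label{le:frac}
If $\alpha$ is small enough, then for almost every $E\in J$, a.s., the vector $u$ with entries $u(v)=\langle\delta_v,(\bS-E-\ii0)^{-1}\delta_o\rangle$ is real and satisfies
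\[
(\bS-E)u=\delta_o,\qquad \sum_v|u(v)|^{1/4}W(v)^{10}<\infty .
\]
In particular, $\Leb(J\cap\Sigma)=0$.
\end{lem}

\begin{proof}
Let $\Re z\in J$ and $0<\Im z\le1$. Put $q=1/8$ and $\beta=21\alpha$, and assume that $2\beta\le q$. Constants depend only on $J$. For $h,h'\in\C_+$,
\[
h'+zt-\frac{t^2}{h+zt}=\frac{P(t)}{h+zt},\qquad P(t)=(z^2-1)t^2+z(h+h')t+hh' .
\]
For complex numbers, $|a|\vee|b|$ is comparable to $|a+b|+|ab|^{1/2}$. So the roots of $P$ can be labeled in such a way that $|p_1|\asymp|h|$ and $|p_2|\asymp|h'|$.

For $p\in\C$, put $\phi_p(t)=(t+|p|)/|t-p|$. This function is at most $3$ outside $[|p|/2,2|p|]$, and $\int\phi_p^{1/2}dt/t\le C$ on every dyadic interval.

In \eqref{eq:rde}, condition on everything except the largest conductance $t_1$. Then $\log t_1$ has density at most $\alpha$, and $t_1/|h|\le C\phi_{p_1}(t_1)\phi_{p_2}(t_1)$ for the corresponding roots. Hence $\E(t_1/|h|)^{2q}\le C$. The variable $t_1^{-\alpha}$ is standard exponential, and $\E[\rho_o/t_1]=1/(1-\alpha)$. The Cauchy--Schwarz inequality gives
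\begin{equation}\label{eq:apriori}
\E|h|^{-2\beta}\le C,\qquad \E(\rho_o/|h|)^q\le C .
\end{equation}

By H\"older's inequality on dyadic intervals, in the next integral we may replace each of the three factors $|t-p|$ by $t+|p|$. Since $\omega(t)^{10}t^{-\alpha}\le C(1+t^{-\beta})$, we get, for all $h,h'\in\C_+$,
\begin{align}
\int\Bigl|\frac{t^2h}{(h+zt)P(t)}\Bigr|^q\omega^{10}\,d\Pi
&\le C\alpha\int\Bigl(\frac{t|h|}{(t+|h|)^2}\Bigr)^q\Bigl(\frac t{t+|h'|}\Bigr)^q(1+t^{-\beta})\frac{dt}t\notag\\
&\le C\alpha\,(1+|h'|^{-\beta}).\label{eq:contr}
\end{align}
In the same way, the integral with numerator $t^3$ in place of $t^2h$ is at most $C(1+|h'|^{-2\beta})$.

Let $f(v)$ be the product in \eqref{eq:rde}, and set
\[
A_d=\E\Bigl[|h|^{-q}\sum_{v\text{ at depth }d}\bigl(\rho_v|f(v)|^2\bigr)^qW(v)^{10}\Bigr].
\]
Apply the Mecke formula to the first edge of the path to $v$. The other children of the root contribute an independent copy $h'$ of $h$. By \eqref{eq:contr} and \eqref{eq:apriori}, $A_d\le C\alpha A_{d-1}$ for $d\ge2$. For $d=1$, the row sum $\rho_v$ contains the first conductance, and the integral with $t^3$ gives $A_1\le C\alpha A_0+C$. Also $A_0\le C$. Thus $\sum_dA_d\le C$ for small $\alpha$, uniformly in $z$.

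By Fatou's lemma, a.s.\ the weighted sum in the statement, evaluated at $E+\ii\eta$, stays bounded along a sequence $\eta\to0$. This gives the summability of $u$. The vectors $(\bS-E-\ii\eta)^{-1}\delta_o$ are bounded in $\ell^2$ along this sequence. By the spectral theorem they converge in $\ell^2$ to a real solution of $(\bS-E)u=\delta_o$.
\end{proof}

\subsection{Transfer to the finite network}

\begin{lem}[Convergence at real energies]\label{le:transfer}
Let $\alpha$ be small enough, and let $E$ be uniform on $J$. Couple the network, seen from the vertices $1$ and $2$, with independent PWITs $\cT_1$ and $\cT_2$ as in the proof below. Let $u_1,u_2$ be their vectors from Lemma \ref{le:frac}. Then, for $a=1,2$,
\[
\|R(E+w/n)\delta_a-u_a\|\to0\qquad\text{in probability},
\]
both for $w=0$ and locally uniformly in $w\in\C_+$. Vectors are compared by identifying the coupled vertices and extending by zero.
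\end{lem}

\begin{proof}
Let $\alpha\le1/200$ and $\delta_n=n^{-1/(10\alpha)}\le n^{-20}$. The subtree $I_a=\{v\in\cT_a:W(v)\le n^{1/10}\}$ has expected size at most $2n^{1/10}$, and its edges are $\delta_n$-heavy. Reveal all $\delta_n$-heavy edges at the vertices of $I_a$ and at their $\delta_n$-heavy neighbors. The mean heavy degree is $n^{1/10}$, so this involves $O(n^{3/10})$ vertices on average.

The heavy conductances have the same law in the network and in the tree. The usual coupling of binomial and Poisson variables therefore makes the two explorations agree, with no cycle or heavy loop, with probability $1-o(1)$.

At each explored vertex, in either model, the remaining conductances have total mean $O(\delta_n^{1-\alpha})$. With high probability, all these totals are at most $\delta_n^{3/4}$, and all the corresponding row sums are at least $\delta_n^{1/4}$. On this event, $\|S\delta_v-\bS\delta_v\|\le C\delta_n^{1/4}\le Cn^{-5}$ for all $v\in I_a$.

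Put $\wt u_a=u_a\ind_{I_a}$. By Lemma \ref{le:frac}, $n^4\|u_a-\wt u_a\|$ is tight. Hence so is $n^4\|(S-E)\wt u_a-\delta_a\|$. Also, $\|R(E)\|\le n^{2}$ outside a set of energies of measure $2/n$. This proves the case $w=0$.

For $z=E+w/n$, write $R(z)\delta_a=R(E)\delta_a+(w/n)R(z)R(E)\delta_a$. The operator $(w/n)R(z)$ has norm at most $|w|/\Im w$. It tends to $0$ on each fixed $\delta_v$, because $\int\|R(E+w/n)\delta_v\|^2dE=\pi n/\Im w$. Approximating $u_a$ by finitely supported vectors finishes the proof.
\end{proof}

\subsection{Poisson statistics: Proofs of Theorems \ref{th:poi} and \ref{th:vec}(iii)}
Fix $\delta>0$, and let $\lambda$ be uniform on $J$. We describe the crossings in \eqref{eq:cross}. Now $h_1$ and $h_2$ denote the values of $h(\lambda)$ for $\cT_1$ and $\cT_2$. They are i.i.d., real and nonzero. Their law has no atom, since the sum in \eqref{eq:rde} is a nonconstant rational function of $t_1$.

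Recall that $M$ is the block of $G$ on $\{1,2\}$. By Lemma \ref{le:transfer} and the resolvent identity, in probability,
\begin{equation}\label{eq:M}
M(\lambda)\to M_0=\diag(-1/h_a),\qquad n\bigl(M(\lambda+w/n)-M(\lambda)\bigr)\to wM_1,
\end{equation}
where $M_1=\diag(\|u_a\|^2/\rho_a)$. In the limit, the zeros in $t$ of \eqref{eq:det} at $z=\lambda$ solve
\begin{equation}\label{eq:roots}
(h_1+\lambda t)(h_2+\lambda t)=t^2 .
\end{equation}
Almost surely the roots are simple and differ from $\delta$. So $\mathcal R(\lambda)$ converges to the set of real roots larger than $\delta$. Each crossing $t\in\mathcal R(\lambda)$ has the following two properties.

\smallskip
\emph{The new eigenvector is local.} It is proportional to $G(\lambda)(c_1\delta_1+c_2\delta_2)$, where $c$ spans the kernel of the matrix in \eqref{eq:det}. The limiting kernel is one-dimensional, because $M_0^{-1}+tB(\lambda)$ has off-diagonal entry $t\ne0$. By Lemma \ref{le:transfer}, the corresponding unit eigenvector $\psi$ of the modified $S$ converges in $\ell^2$ to a function of $(\lambda,\cT_1,\cT_2)$. Its gradient norm is
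\[
V^t=\sum_{xy\text{ heavy}}\bigl|2S_{xy}\psi(x)\psi(y)-\lambda(K_{xy}\psi(x)^2+K_{yx}\psi(y)^2)\bigr|,
\]
computed in the modified network. This is a Lipschitz function of the unit vector $\psi$, so it converges too. Thus
\[
\frac12\sum_{t\in\mathcal R(\lambda)}\frac{\alpha t^{-\alpha}}{V^t\vee\delta}-\Theta(\lambda,\cT_1,\cT_2)\to0
\]
in probability, for a bounded measurable function $\Theta$. Let $\nu_\delta(\lambda)$ be the mean of $\Theta$ over the two trees. If $h_1h_2>0$, then \eqref{eq:roots} has a positive root. So, for almost every $\lambda\in J$, we have $\nu_\delta(\lambda)>0$ for small $\delta$.

\smallskip
\emph{The other eigenvalues do not move.} By \eqref{eq:M}, $n$ times the increment of $M^{-1}+(t-t_{12})B$ between $\lambda$ and $\lambda+w/n$ tends to $-w(M_0^{-1}M_1M_0^{-1}+tI)$. The matrix in parentheses is positive definite, and the kernel at $\lambda$ is one-dimensional. Hence $n$ times \eqref{eq:det} at $z=\lambda+w/n$ tends to a nonzero multiple of $w$. Take logarithmic derivatives, as in \eqref{eq:pert}. We find that the local process of the modified network at $\lambda$ is $\Xi_{n,\lambda}+\delta_0$, up to an error that tends vaguely to $0$ in probability.

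\smallskip
Let $g\ge0$ be smooth with compact support, let $\theta\in[0,1]$, and put $F(\xi,\Xi)=g(\xi)e^{-\theta g(\xi)-\theta\Xi(g)}$. For fixed $E$, write $\xi_j=n(\lambda_j-E)$. Apply \eqref{eq:cross} with $H(\lambda_j)=F(\xi_j,\Xi_{n,E}-\delta_{\xi_j})/(V_j\vee\delta)$, and substitute $\lambda=E+\xi/n$. The two properties and bounded convergence give, in $L^1(J,dE)$,
\[
\E\sum_j\frac{V_j}{V_j\vee\delta}F(\xi_j,\Xi_{n,E}-\delta_{\xi_j})
=\int\E\bigl[\Theta(E+\xi/n,\cT_1,\cT_2)F(\xi,\Xi_{n,E})\bigr]d\xi+o(1).
\]
Approximate $\Theta$ in $L^1$ by a bounded continuous function of $\lambda$ and of finitely many conductances. The process $\Xi_{n,E}$ does not depend on the labeling, so we may average this function over all pairs of roots. By the local law of large numbers, the right side equals
\begin{equation}\label{eq:mecke}
\nu_\delta(E)\int\E F(\xi,\Xi_{n,E})\,d\xi+o(1).
\end{equation}

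By Lemma \ref{le:move}, applied to a neighborhood of $J$, removing the factor $V_j/(V_j\vee\delta)$ causes an error in $L^1(J)$ that vanishes as $n\to\infty$ and then $\delta\to0$. Take $\theta=0$ and use $\E\mu_K\to\wt\mu_\alpha$. This shows that $\nu_\delta\le\nu$ a.e.\ and that $\nu_\delta\to\nu$ in $L^1(J)$. In particular, $\nu>0$ a.e.\ on $J$.

For $\Lambda_n(\theta,E)=\E e^{-\theta\Xi_{n,E}(g)}$, formula \eqref{eq:mecke} now reads
\[
\partial_\theta\Lambda_n=-\nu(E)\,\Lambda_n\int ge^{-\theta g}+o(1)\qquad\text{in }L^1([0,1]\times J).
\]
Hence $\Lambda_n(1,E)\to\exp\bigl(-\nu(E)\int(1-e^{-g})\bigr)$ in $L^1(J)$. This is the Laplace functional of the Poisson process. Using a countable convergence determining family of functions $g$, and subsequences along which the convergence holds a.e., we obtain Theorem \ref{th:poi}.

Finally, apply \eqref{eq:cross} with
\[
H(\lambda_j)=\frac{\ind_J(\lambda_j)}{V_j\vee\delta}\ \min_{|I|\le L}\sum_{x\notin I}\psi_j(x)^2 .
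\]
The eigenvectors at crossings converge in $\ell^2$. So the right side of \eqref{eq:cross}, divided by $n$, vanishes as $n\to\infty$ and then $L\to\infty$. Together with Lemma \ref{le:move}, this proves Theorem \ref{th:vec}(iii). \qed

\appendix

\section{The matrix Cauchy law}\label{app:cauchy}

The standard Cauchy matrix $\cC_m$ is the real symmetric $m\times m$ matrix with density proportional to $\det(I+X^2)^{-(m+1)/2}$. For a complex symmetric $B$ with $\Im B$ positive definite, let $\Cau(B)$ be the law of $\Re B+(\Im B)^{1/2}\cC_m(\Im B)^{1/2}$. The following facts are classical \cite{Hua,Br}.

\begin{lem}[Properties of the Cauchy law]\label{le:cauchy}
Let $X$ be a $k\times k$ matrix with law $\Cau(B)$.
\begin{enumerate}
\item[(i)] The law of $-X^{-1}$ is $\Cau(-B^{-1})$. In particular, $\cC_k^{-1}$ has the law of $\cC_k$.
\item[(ii)] If $A$ is a real $k\times m$ matrix of rank $m$ and $A'$ is real symmetric, then $A^\top XA+A'$ has law $\Cau(A^\top BA+A')$.
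\item[(iii)] As $m\to\infty$, the spectrum of $m\,\cC_m^{-1}$ converges in law to $\Sine(1/\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
The density of $\Cau(B)$ is proportional to $|\det(X-B)|^{-k-1}$, and inversion has Jacobian $|\det X|^{-k-1}$. This gives (i). By orthogonal invariance, (ii) reduces to the fact that an $m\times m$ corner of $\cC_k$ has the law of $\cC_m$ \cite{Hua,Br}. For (iii), write the eigenvalues of $\cC_m$ as $\cot(\vartheta_j/2)$. The angles have density proportional to $\prod_{j<l}|e^{\ii\vartheta_j}-e^{\ii\vartheta_l}|$. This is the circular orthogonal ensemble, for which $\{m\vartheta_j/2\}$ converges to $\Sine(1/\pi)$ \cite{Fo}.
\end{proof}

\section{Planting: Proof of Lemma \ref{le:plant}}\label{app:plant}

Let $N$ be the number of inner vertices. Consider the i.i.d.\ network on $n+N$ vertices, still normalized by $a_n$, and let $\Xi_n^+$ be its local process at $E_n$. Fix $\eps>0$. Call an injection of the vertices of $\cF$ into this network a \emph{copy} if both of the following hold:
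\begin{itemize}
\item each edge of $\cF$ with conductance $c$ is sent to an edge with conductance in $(c,c+\eps)$;
\item at the image of each inner vertex, the other conductances add up to at most $\eps$.
\end{itemize}
Weight each copy by $\varphi$, evaluated at the row sums of its ports without the edges to its inner vertices. Let $\mathcal X$ be the total weight.

Each edge condition has probability of order $1/n$. Each vertex condition has a positive limiting probability, since a positive stable law charges $(0,\eps)$. So $\E\mathcal X\asymp n^{k}$, where $k$ is the number of components of $\cF$. Two overlapping copies share a nonempty forest, so such pairs contribute $O(n^{2k-1})$ to $\E\mathcal X^2$. Two disjoint copies are asymptotically independent, because they depend on boundedly many common conductances, which tend to $0$ in probability. Hence $\mathcal X/\E\mathcal X\to1$ in $L^2$.

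Let $\Omega$ be the event that the identity is a copy, with the inner vertices labeled $n+1,\dots,n+N$. This event is independent of the network on $\{1,\dots,n\}$. By exchangeability,
\begin{equation}\label{eq:bias}
\frac{\E[\varphi\,F(E_n,\Xi_n^+)\mid\Omega]}{\E\varphi}=\frac{\E[\mathcal X F(E_n,\Xi_n^+)]}{\E\mathcal X}=\E F(E_n,\Xi_n^+)+o(1).
\end{equation}

On $\Omega$, the network is the one glued to $\cF$, plus extra conductances of total size $O(\eps)$ at the inner vertices. Let $S^+$ and $S^\cF$ be the two symmetrized kernels, and let $\eps_x$ be the extra conductance at $x$. Then $S^+=\Lambda S^\cF\Lambda+S''$, where $\Lambda$ is diagonal with $0\le1-\Lambda_{xx}\le\eps_x/\rho^\cF_x$. The matrix $S''$ has rank at most $2N$ and Hilbert--Schmidt norm $O(\sqrt\eps)$. In trace norm,
\[
\|S^+-S^\cF\|_1\le 2\sum_{p<x\le n}\frac{\eps_x}{\rho_x}+O(\sqrt\eps).
\]
For $p<x\le n$, the mean of $\eps_x$ given $\Omega$ and the network on $\{1,\dots,n\}$ is $O(\eps/n)$. Moreover, $n^{-1}\sum_x1/\rho_x$ is tight. This follows from $\dP(\rho_x\le u)\le\exp(-n\cL((a_nu,\infty)))$ and Potter's bounds. So $\|S^+-S^\cF\|_1\to0$ in probability as $n\to\infty$ and then $\eps\to0$.

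Lidskii's inequality gives
\[
\int\bigl|\Xi^+_{n,E}(g)-\Xi^\cF_{n,E}(g)\bigr|\,dE\le\|g'\|_1\,\|S^+-S^\cF\|_1 .
\]
Since $E_n$ has a bounded density, \eqref{eq:bias} becomes
\[
\E[\varphi\,F(E_n,\Xi^\cF_n)]=\E\varphi\;\E F(E_n,\Xi_n^+)+o(1).
\]
Apply the same argument to a star on the $N$ inner vertices, with no port. Gluing this star only adds eigenvalues in $\{0,\pm1\}$, at positive distance from $A$. Hence $\E F(E_n,\Xi_n^+)=\E F(E_n,\Xi_n)+o(1)$, and the lemma follows. \qed

\end{document}
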